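\documentclass[letterpaper]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{appendix}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}

\def\W{\mathcal{W}}
\def\LL{\mathcal{L}}
\def\E{\mathcal{E}}
\def\RR{\mathbb{R}}
\def\Lie{\mathsf{L}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title{Universal dynamics of ancient Ricci flows with bounded entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ma and Zhang proved that, under suitable curvature conditions, an ancient Ricci flow is noncollapsed exactly when Perelman's entropy is bounded. We ask how much an entropy bound restricts the long-time behavior of such a flow. In dimension at least eight it imposes no restriction. Every homeomorphism of a compact metrizable space is realized, modulo isometry, by the time-one map of the Ricci flow on a family of eternal solutions with uniformly bounded curvature and entropy. These solutions are limits of noncollapsed flows on closed manifolds. We also obtain an infinite-dimensional family of steady gradient solitons with bounded entropy.
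\end{abstract}

\section{Introduction}

Perelman \cite{Per02} put his entropy to two uses. He showed that the Ricci flow on a closed manifold has no periodic orbits other than solitons, and that it does not collapse in finite time. The second use survives on blow-up limits, which are ancient and usually noncompact. Zhang \cite{Zh20} proved Perelman's assertion that noncollapsing is equivalent to bounded entropy for ancient flows with bounded nonnegative curvature operator. Ma and Zhang \cite{MZ21} replaced the sign condition by $|{\Rm}|\le CR$ and a consequence of Hamilton's Harnack inequality. An entropy bound is also the hypothesis of Bamler's structure theory \cite{Bam20}. Ancient flows with bounded entropy thus form the natural class in which to look for singularity models, and one would like to classify them.

It is less clear whether the first use survives, that is, whether this class retains the gradient-like character of the flow on closed manifolds. There is a good deal of evidence for rigidity. The three-dimensional $\kappa$-solutions have been classified \cite{Bre20,BDS21}, as have the noncollapsed four-dimensional steady solitons with nonnegative sectional curvature \cite{De26}. Li \cite{Li26} parametrized the ancient flows with a smooth compact tangent shrinker. Complete shrinking breathers with Ricci curvature bounded below are solitons \cite{CZ21}; see also \cite{LZ17,Zh18}. Steady breathers were excluded under conditions at infinity by Q.~S.~Zhang \cite{QZ14}. Topping \cite{To21} found nontrivial expanding breathers, but these are not ancient.

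In this paper we show that, in high dimensions, ancient flows with bounded entropy are as far from gradient-like as possible. We first fix the terminology.

\begin{Definition}
Let $(M^n,g)$ be a Riemannian manifold. For $\tau>0$ and $u\in C_c^\infty(M)$ with $\int u^2dg=1$, let
\[
\W(g,u,\tau)=\int_M\Big(\tau\big(4|\nabla u|^2+Ru^2\big)-u^2\log u^2\Big)dg-\frac n2\log(4\pi\tau)-n,
\]
and let $\mu(g,\tau)=\inf_u\W(g,u,\tau)$ and $\nu(g)=\inf_\tau\mu(g,\tau)$. A Ricci flow has \emph{bounded entropy} if $\inf_t\nu(g(t))>-\infty$.
\end{Definition}

This condition implies the bound on the pointed entropies used in \cite{MZ21}, and it implies $\kappa$-noncollapsing on all scales \cite{Per02}.

\begin{Definition}
A Ricci flow is \emph{eternal} if it is defined for all $t\in\RR$. It is a \emph{steady breather} if two of its time-slices are isometric. A metric $g$ is a \emph{steady soliton} if $2\Ric=\Lie_Xg$ for a complete vector field $X$, where $\Lie$ is the Lie derivative. It is a \emph{steady gradient soliton} if $X$ can be chosen to be a gradient.
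\end{Definition}

Our main result is as follows.

\begin{Theorem}\label{main}
Let $n\ge8$. There are constants $\Lambda$ and $Y$, depending only on $n$, with the following property. Let $F$ be a homeomorphism of a compact metrizable space $Z$. Then there are complete eternal Ricci flows $g_p(t)$ on $S^2\times\RR^{n-2}$, depending continuously on $p\in Z$ in the $C^\infty_{\rm loc}$ topology, such that the following hold.
\begin{enumerate}[(1)]
\item $|{\Rm}|\le\Lambda$, $R>0$, and $\nu(g_p(t))\ge-Y$ for all $p$ and $t$.
\item $g_p(t+1)$ is isometric to $g_{F(p)}(t)$ for all $p$ and $t$.
\item $g_p(0)$ is isometric to $g_q(0)$ only if $p=q$.
\item Each $g_p(t)$ is a smooth pointed limit of Ricci flows $(M_i,g_i(t))_{t\in[-i,i]}$ on closed manifolds, with $|{\Rm}|\le2\Lambda$ and $\mu(g_i(t),\tau)\ge-Y$ for all $\tau\le i$.
\end{enumerate}
\end{Theorem}

\noindent\emph{Remarks}:
\begin{enumerate}
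\item By (2) and (3), the time-one map of the Ricci flow on these isometry classes is conjugate to $F$. Any classification of ancient flows with bounded curvature and bounded entropy must therefore contain all of topological dynamics. By (4), so must any classification of the noncollapsed limits studied in \cite{Bam20}.
\item The flows do not satisfy $|{\Rm}|\le CR$. We do not claim that they are blow-up limits of a single closed Ricci flow, and we do not know whether the theorem holds for $4\le n\le7$.
\end{enumerate}

Taking $F$ to be the shift on $[0,1]^{\mathbb Z}$ gives the following.

\begin{Corollary}[Chaos under an entropy bound]
For $n\ge8$ there is a compact family of complete $n$-dimensional metrics, with uniformly bounded curvature and entropy, whose isometry classes are permuted by the time-one map of the Ricci flow. This map has infinite topological entropy, a dense orbit, and a dense set of periodic orbits. The periodic orbits of period greater than one are steady breathers that are not solitons.
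\end{Corollary}

The construction starts from the product of the Bryant soliton $\Sigma$, with potential $f$, and a linearly unstable Ricci-flat manifold $N$. In the frame of the soliton, a perturbation is carried from infinity toward the tip, while the instability of $N$ amplifies it. We scale $N$ so that perturbations of size $e^{-f/2}$ still decay. A perturbation with a slower spatial decay can then reach the tip with a definite size. The end of $\Sigma$ thus stores a signal, which the tip reads as time passes. We show that every small eternal solution of one \emph{linear scalar} equation on $\Sigma$ gives an eternal Ricci flow. We also show that the linear solution can be recovered, up to symmetry, from the isometry class of a single time-slice.

This mechanism is borrowed from the theory of fronts invading an unstable state. The exponential weights go back to Sattinger \cite{Sa76}. Infinite-dimensional families of entire solutions of the Fisher--KPP equation were found by Hamel and Nadirashvili \cite{HN01}, and chaos for linear drift-diffusion semigroups by Desch, Schappacher, and Webb \cite{DSW97}. Band-limited signals are used to embed dynamical systems in \cite{GT20}. On the geometric side we use B\"ohm's Ricci-flat metrics \cite{Bo98,Bo99}, the instability of their cones \cite{GHP03,HHS14}, and an inequality of Anderson and Chow \cite{AC05}.

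The fixed points of $F$ are of separate interest. The families of noncollapsed steady gradient solitons known to us, such as Lai's \cite{Lai24}, depend on finitely many parameters.

\begin{Theorem}\label{steady}
In Theorem \ref{main}, $g_p(0)$ is a steady soliton if and only if $F(p)=p$, and in this case it is a steady gradient soliton. Consequently, for $n\ge8$, the manifold $S^2\times\RR^{n-2}$ carries a continuous family of pairwise non-isometric complete steady gradient solitons, parametrized by the Hilbert cube, with positive scalar curvature and uniformly bounded curvature and entropy.
\end{Theorem}

The paper is organized as follows. In section 2 we describe the background soliton and invert its linearized operator. In section 3 we construct the eternal flows and bound their entropy. In section 4 we recover the linear solution from the geometry. Items (1)--(3) of Theorem \ref{main} are proved in section 5, and Theorem \ref{steady} in section 6. Item (4) is proved in the appendix.

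\section{An unstable steady soliton}

Let $\Sigma=\RR^3$ carry the Bryant soliton $g_\Sigma=ds^2+\varphi(s)^2g_{S^2}$, with tip $o$ and potential $f=f(s)$. We write $R_0$ for its scalar curvature and normalize so that
\[
\Ric=\nabla^2f,\qquad R_0+|\nabla f|^2=1,\qquad f(o)=0.
\]
Let $K_1$ and $K_2$ be the radial and the spherical sectional curvature. We recall the following facts; see \cite[Chapter 1]{RFTA-I}. The soliton is $\kappa$-noncollapsed and has \emph{bounded geometry}, that is, its injectivity radius is positive and each derivative of its curvature is bounded. The functions $K_1$, $K_2$, $\varphi'$ are positive, and as $s\to\infty$,
\begin{equation}\label{bryant}
f'\to1,\qquad\varphi\asymp s^{1/2},\qquad K_1\asymp s^{-2},\qquad K_2\asymp s^{-1}.
\end{equation}
In particular $R_0\asymp s^{-1}$ and $-R_0'=4K_1f'\asymp s^{-2}$. With $\Delta_f=\Delta+\nabla_{\nabla f}$ we have $\Delta_fR_0=-2|{\Ric}|^2$ and $\Delta_ff=1$.

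Let $N=\RR^3\times S^2$ carry B\"ohm's complete Ricci-flat metric \cite{Bo98,Bo99}
\[
g_N=dr^2+b_1(r)^2g_{S^2}+b_2(r)^2g_{S^2}.
\]
Its blow-downs converge smoothly, away from the vertex, to the cone $dr^2+\frac{r^2}3(g_{S^2}+g_{S^2})$. Hence $N$ has bounded geometry and Euclidean volume growth, and its curvature tends to zero at infinity.

For a $2$-tensor $h$ we write $(\mathring Rh)_{ij}=R_{ikjl}h_{kl}$, with $R_{ijij}$ the sectional curvature. The Lichnerowicz Laplacian is $\Delta_Lh=\Delta h+2\mathring Rh-\Ric\cdot h-h\cdot\Ric$. On $2$-forms it is the nonpositive Hodge Laplacian.

\begin{Lemma}\label{eigen}
After scaling $g_N$, the top of the $L^2$ spectrum of $\Delta_L$ on $2$-tensors on $N$ is the eigenvalue
\[
\lambda=\frac6{25}.
\]
It has a symmetric eigentensor $h_0\ne0$ that is trace-free and divergence-free, and $h_0$ and its derivatives tend to zero at infinity.
\end{Lemma}

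\begin{proof}
We follow \cite{GHP03,HHS14}. On the cone, let $e$ be the symmetric tensor with eigenvalues $0$, $1$, $-1$ on the radial direction and on the two spheres. The sectional curvature is $2r^{-2}$ on each sphere and $-r^{-2}$ on the planes spanned by one vector from each sphere. It follows that $\langle\mathring Re,e\rangle=4r^{-2}|e|^2$ and $|\nabla e|^2=2r^{-2}|e|^2$. For $h=u(r)e$ we obtain
\[
\int\big(|\nabla h|^2-2\langle\mathring Rh,h\rangle\big)=c\int_0^\infty\big(u'^2-6r^{-2}u^2\big)r^4dr,\qquad c>0.
\]
The sharp Hardy constant in dimension five is $\frac94<6$. So this integral is negative for some $u\in C_c^\infty(0,\infty)$. Transplanting $h$ to a large annulus of $N$, we see that $\Delta_L$ has positive spectrum on $N$.

Since the curvature decays, the essential spectrum lies in $(-\infty,0]$. The top of the spectrum is therefore a positive eigenvalue, which we scale to be $\lambda$. An eigentensor $h_0$ is symmetric, because $\Delta_L\le0$ on $2$-forms. By elliptic estimates, all its derivatives lie in $L^2$ and tend to zero at infinity. On a Ricci-flat manifold, $\tr h_0$ and $\Div h_0$ solve $\Delta v=\lambda v$, so they vanish.
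\end{proof}

From now on
\[
(M,g_0)=(\Sigma,g_\Sigma)\times(N,g_N).
\]
This is a steady gradient soliton with potential $f$, scalar curvature $R_0$, and Ricci tensor $\Ric_0\ge0$. Norms and derivatives refer to $g_0$ unless we say otherwise. On $2$-tensors let
\[
\LL=\Delta_L+\Lie_{\nabla f}=\Delta_f+2\mathring R.
\]
Since $|\nabla f|^2=1-R_0$ and $\Delta f=R_0$, we have
\begin{equation}\label{conj}
\widetilde\LL:=e^{f/2}\LL e^{-f/2}=\Delta+2\mathring R-\tfrac14(1+R_0).
\end{equation}

\begin{Lemma}\label{gap}
There is $\sigma>0$ such that $\int\langle\widetilde\LL h,h\rangle\le-\sigma\int|h|^2$ for all compactly supported $2$-tensors $h$ on $M$.
\end{Lemma}

\begin{proof}
The splitting $TM=T\Sigma\oplus TN$ divides the $2$-tensors into four parallel subbundles, each preserved by $\widetilde\LL$. On the two mixed ones $\mathring R=0$, and we may take $\sigma=\frac14$. On $T^*N\otimes T^*N$, Lemma \ref{eigen} applied on each slice $\{x\}\times N$ gives $\sigma=\frac14-\lambda=\frac1{100}$.

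It remains to treat $T^*\Sigma\otimes T^*\Sigma$. Let
\[
P=\frac{|{\Ric_0}|^2}{R_0}=K_2+\frac{3K_1^2}{2K_1+K_2}.
\]
We claim that $\mathring R\le P$, which is a case of the inequality of \cite{AC05}. In an adapted frame, $\mathring R$ has the eigenvalues $\pm K_1$ and $\pm K_2$ on off-diagonal tensors. On diagonal tensors its eigenvalues are $-K_2$ and the roots of $x^2-K_2x-2K_1^2$. The positive root exceeds both $K_1$ and $K_2$. It is at most $P$, because
\[
P^2-K_2P-2K_1^2=\frac{K_1^2(K_1-K_2)^2}{(2K_1+K_2)^2}\ge0.
\]

By Kato's inequality, it now suffices to show that the scalar operator $H=-\Delta+\frac14(1+R_0)-2P$ on $\Sigma$ has positive bottom of spectrum. The identity $\Delta_fR_0=-2PR_0$ says that $H(e^{f/2}R_0)=0$. Since this solution is positive, $H\ge0$. The potential of $H$ tends to $\frac14$ at infinity. So if the bottom of the spectrum were $0$, it would be a simple eigenvalue with a radial eigenfunction. Regular radial solutions are unique up to a factor, and $e^{f/2}R_0\notin L^2$. This is a contradiction.
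\end{proof}

Fix $\alpha\in(0,1)$. For a tensor $h$ on $M\times\RR$, $m\in\{0,2\}$, and $a\ge0$, let
\[
\|h\|_{m,a}=\sup_{(z,t)\in M\times\RR}e^{af(z)}\,\|h\|_{C^{m+\alpha,(m+\alpha)/2}(B(z,1)\times[t-1,t])}.
\]

\begin{Proposition}\label{inverse}
For every $2$-tensor $G$ with $\|G\|_{0,1/2}<\infty$, the equation $(\partial_t-\LL)k=G$ on $M\times\RR$ has a unique solution with $\|k\|_{2,1/2}<\infty$. It satisfies $\|k\|_{2,1/2}\le C\|G\|_{0,1/2}$, and it is symmetric if $G$ is. The same holds with $N$ replaced by $\RR^5$.
\end{Proposition}

\begin{proof}
By (\ref{conj}), we need to invert $\partial_t-\widetilde\LL$ on the unweighted spaces. Let $h$ be a bounded solution of $\partial_th=\widetilde\LL h$ for $t\ge0$. Fix $z\in M$ and let $\eta=e^{-\delta\dist(z,\cdot)}$, where $\delta^2=\sigma/2$. Bishop's theorem gives $\int\eta^2\le C$ uniformly in $z$. Applying Lemma \ref{gap} to $\eta h\in W^{1,2}$, we get
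\[
\frac12\frac d{dt}\int\eta^2|h|^2\le-\sigma\int\eta^2|h|^2+\int|\nabla\eta|^2|h|^2\le-\frac\sigma2\int\eta^2|h|^2.
\]
We use the local $L^2$ to $L^\infty$ estimate for $t\ge1$ and the maximum principle for $t\le1$. This gives
\[
\|e^{t\widetilde\LL}\|_{L^\infty\to L^\infty}\le Ce^{-\sigma t/2}.
\]
Hence $\int_{-\infty}^te^{(t-t')\widetilde\LL}\widetilde G(t')\,dt'$ is the unique bounded solution with bounded source $\widetilde G$. Interior Schauder estimates finish the proof. Lemma \ref{gap} and this argument apply without change to $\Sigma\times\RR^5$.
\end{proof}

\section{Eternal flows and their entropy}

For a metric $g$ on $M$, let $W(g)^k=g^{ij}\big(\Gamma_{ij}^k(g)-\Gamma_{ij}^k(g_0)\big)$ be the DeTurck vector field, and let $X(g)=\nabla f+W(g)$. We consider the equation
\begin{equation}\label{deturck}
\partial_tg=-2\Ric(g)+\Lie_{X(g)}g,
\end{equation}
of which $g_0$ is a stationary solution. By the standard computation \cite{Sh89}, for $g=g_0+h$ it reads
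\[
(\partial_t-\LL)h=Q(h),\qquad Q(h)=(g^{ab}-g_0^{ab})\nabla_a\nabla_bh+q(h,\nabla h).
\]
Here $q$ is smooth near $(0,0)$ and vanishes there to second order, and its coefficients are built from $g_0$ and its curvature. Thus, for $h$ and $h'$ small in $\|\cdot\|_{2,1/4}$,
\begin{equation}\label{quad}
\|Q(h)-Q(h')\|_{0,1/2}\le C\big(\|h\|_{2,1/4}+\|h'\|_{2,1/4}\big)\|h-h'\|_{2,1/4}.
\end{equation}

Let $\mathcal H$ be the Banach space of smooth functions $\phi$ on $\Sigma\times\RR$ such that
\begin{equation}\label{linear}
\partial_t\phi=\Delta_f\phi+\lambda\phi,\qquad\|\phi\|:=\sup_{\Sigma\times\RR}e^{f/4}|\phi|<\infty.
\end{equation}
For $\phi\in\mathcal H$ we have $(\partial_t-\LL)(\phi h_0)=0$, and interior estimates bound each derivative of $\phi$ by $C\|\phi\|e^{-f/4}$. We put
\[
\chi_\phi=\Delta\phi+\lambda\phi=(\partial_t-f'\partial_s)\phi.
\]
Below, $\varepsilon>0$ is a small absolute constant, which we decrease finitely many times.

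\begin{Proposition}\label{existence}
For each $\phi\in\mathcal H$ with $\|\phi\|\le\varepsilon$, there is a unique solution
\[
g_\phi=g_0+\phi h_0+k_\phi
\]
of (\ref{deturck}) on $M\times\RR$ with $\|k_\phi\|_{2,1/2}\le\varepsilon$. It is smooth and has the following properties.
\begin{enumerate}[(1)]
\item $|\nabla^jk_\phi|+|\nabla^jW(g_\phi)|\le C_j\varepsilon^2e^{-f/2}$ for every $j\ge0$.
\item $\Ric(g_\phi)=\Ric_0-\frac12\chi_\phi h_0+O(\varepsilon^2e^{-f/2})$. The same formula holds for the Ricci endomorphism, and $R(g_\phi)=R_0+O(\varepsilon^2e^{-f/2})$.
\item The map $\phi\mapsto g_\phi$ commutes with time translations. It is continuous from locally uniform convergence to $C^\infty_{\rm loc}$ convergence.
\end{enumerate}
\end{Proposition}

\begin{proof}
We have $\|\phi h_0\|_{2,1/4}\le C\varepsilon$, and $\|k\|_{2,1/4}\le\|k\|_{2,1/2}$ since $f\ge0$. By (\ref{quad}) and Proposition \ref{inverse}, the map $k\mapsto(\partial_t-\LL)^{-1}Q(\phi h_0+k)$ is a contraction of the closed ball $\|k\|_{2,1/2}\le\varepsilon$. Its fixed point has norm at most $C\varepsilon^2$. Differentiating the equation and applying interior Schauder estimates gives the higher derivative bounds for $k_\phi$.

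The linearization of $W$ is $\Div h-\frac12\nabla\tr h$. It vanishes on $\phi h_0$, because $h_0$ is trace-free and divergence-free and $\nabla\phi$ is tangent to $\Sigma$. This gives (1). For the same reason, the linearized Ricci tensor of $\phi h_0$ is $-\frac12\Delta_L(\phi h_0)=-\frac12\chi_\phi h_0$. All remaining terms in $\Ric(g_\phi)$ involve $k_\phi$ or are at least quadratic in $\phi$. Since $h_0\cdot\Ric_0=0$ and $\tr h_0=0$, this proves (2). Item (3) follows from uniqueness, the uniform derivative bounds, and the Arzel\`a--Ascoli theorem.
\end{proof}

The vector field $X(g_\phi(t))$ is bounded. Let $\Phi^\phi_t$ be the flow of $-X(g_\phi(t))$ with $\Phi_0^\phi={\rm id}$. Then
\[
\widetilde g_\phi(t)=(\Phi_t^\phi)^*g_\phi(t)
\]
is a complete eternal Ricci flow, and its curvature is bounded independently of $\phi$. We now bound its entropy by comparison with $g_0$.

\begin{Lemma}\label{compare}
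Let $g$ and $g'$ be metrics on an $n$-manifold with $\frac12g'\le g\le2g'$, and let $J=dg/dg'$. Suppose that $R_{g'}+2|\nabla\log J|_{g'}^2\le4R_g+A$ for a constant $A\ge0$. Then
\[
\W(g,u,\tau)\ge\W\big(g',uJ^{1/2},\tau/4\big)-\frac{\tau A}4-\frac{3n}2\log2.
\]
\end{Lemma}

\begin{proof}
Let $v=uJ^{1/2}$, so that $v^2dg'=u^2dg$. Then $4|\nabla v|_{g'}^2\le J\big(16|\nabla u|_g^2+2u^2|\nabla\log J|_{g'}^2\big)$, and therefore
\[
\int\big(4|\nabla v|_{g'}^2+R_{g'}v^2\big)dg'\le4\int\big(4|\nabla u|_g^2+R_gu^2\big)dg+A.
\]
Moreover, $|\log v^2-\log u^2|=|\log J|\le\frac n2\log2$. The lemma follows from the definition of $\W$.
\end{proof}

\begin{Proposition}\label{entropy}
Let $n\ge8$ and $\|\phi\|\le\varepsilon$. Then $\frac12R_0\le R(g_\phi)\le2R_0$, and the product of $g_\phi(t)$ with Euclidean $\RR^{n-8}$ satisfies $\nu\ge-Y(n)$ for all $t$.
\end{Proposition}

\begin{proof}
By \cite[Theorem 1.14]{CMZ21b} (see also \cite{CMZ21a}), a complete ancient flow with bounded curvature and bounded pointed Nash entropy has $\nu>-\infty$ on each time-slice. The Nash entropy of the Bryant soliton is bounded by \cite{Zh20} or \cite{MZ21}. That of the static flow on $N$ is bounded because its heat kernel is at most $C\tau^{-5/2}$, by Euclidean volume growth and \cite{LY86}. The Nash entropy is additive under products. Hence $\nu(g_0\times g_{\RR^{n-8}})>-\infty$.

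By (\ref{bryant}) we have $e^{-f/2}\le CR_0$. So for small $\varepsilon$, Proposition \ref{existence} gives the bounds on $R(g_\phi)$, as well as $|\nabla\log J|^2\le\frac12R_0$ for $J=dg_\phi/dg_0$. Now apply Lemma \ref{compare} with $A=0$.
\end{proof}

\section{Recovering the linear solution from the geometry}

The goal of this section is the following statement.

\begin{Proposition}\label{injective}
Let $\phi,\psi\in\mathcal H$ have norm at most $\varepsilon$. If $g_\phi(0)$ and $g_\psi(0)$ are isometric, then $\phi=\pm\,\psi\circ\gamma$ on $\Sigma\times\RR$ for some $\gamma\in O(3)$.
\end{Proposition}

We write the points of $M$ with $s>0$ as $(s,\theta,y)\in(0,\infty)\times S^2\times N$. The symbol $\E$ denotes any quantity bounded by $Cs^Ce^{-f/2}$ on $\{s\ge C\}$, with $C$ independent of $t$, $\theta$, and $y$. Since $f'\to1$, the integral over $[s,\infty)$ of such a quantity is again of the form $\E$.

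\begin{Lemma}\label{asymptotic}
Let $\Psi$ be a diffeomorphism of $M$ with $\Psi^*g_\psi(t)=g_\phi(t)$ for some $t$. Then there is an isometry $\Gamma=\gamma\times\beta$ of $g_0$, with $\gamma\in O(3)$ and $\beta$ an isometry of $N$, such that
\[
\dist(\Psi,\Gamma)=\E,\qquad\chi_\phi h_0-\Gamma^*(\chi_\psi h_0)=\E\quad\text{at time }t.
\]
\end{Lemma}

\begin{proof}
Write $\Psi(s,\theta,y)=(\hat s,\Theta,\Xi)$. Since $\Psi$ preserves scalar curvature, Proposition \ref{entropy} and (\ref{bryant}) give $\hat s\asymp s$ for large $s$. By Proposition \ref{existence}(2) and $-R_0'\asymp s^{-2}$,
\[
|\hat s-s|\le Cs^2\exp\big(-\tfrac12f(\min\{s,\hat s\})\big).
\]
This first gives $|\hat s-s|\le1$ for large $s$, and then $\hat s-s=\E$.

Next, split $TM$ into the radial line, the tangent plane of $S^2$, and $TN$. By Proposition \ref{existence}(2), the Ricci endomorphisms of both metrics are block diagonal up to an error $\E$, with blocks
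\[
2K_1\asymp s^{-2},\qquad K_1+K_2\asymp s^{-1},\qquad O(e^{-f/4}).
\]
The differential $d\Psi$ is bounded and intertwines the two endomorphisms. So each of its blocks $B_{ij}$ satisfies $\hat D_iB_{ij}-B_{ij}D_j=\E$, where $D_j$ and $\hat D_i$ are the Ricci blocks at the point and at its image. If $i\ne j$, one of these two blocks is scalar and their eigenvalues are separated by at least $cs^{-2}$. Hence $B_{ij}=\E$ for $i\ne j$. In particular,
\[
|\partial_s\Theta|+|\partial_y\Theta|+|\partial_s\Xi|+|\partial_\theta\Xi|=\E.
\]

Integrating in $s$, we find that $\Theta$ and $\Xi$ converge as $s\to\infty$, with errors $\E$. The limits are maps $\gamma(\theta)$ and $\beta(y)$ that do not depend on the other variable. Both metrics approach $g_0$ as $s\to\infty$, and $\varphi(\hat s)/\varphi(s)\to1$. So $\gamma$ and $\beta$ are $1$-Lipschitz. The same argument applied to $\Psi^{-1}$ produces $1$-Lipschitz inverses. Thus $\gamma$ and $\beta$ are isometries, and $\dist(\Psi,\Gamma)=\E$.

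The map $\Upsilon=\Gamma^{-1}\circ\Psi$ satisfies $\Upsilon^*(\Gamma^*g_\psi)=g_\phi$ and moves points by $\E$. In $g_0$-normal coordinates of fixed radius, its second derivatives are bounded, by the transformation law of the Christoffel symbols. Interpolation gives
\[
|d\Upsilon-{\rm id}|\le Cs^Ce^{-f/4}.
\]
Let $v\in TN$ be a unit vector. We expand both sides of
\[
\Ric(g_\phi)(v,v)=\Ric(\Gamma^*g_\psi)(d\Upsilon\,v,d\Upsilon\,v)
\]
by Proposition \ref{existence}(2). The term $\Ric_0(d\Upsilon\,v,d\Upsilon\,v)$ is $\E$, since the $T\Sigma$ component of $d\Upsilon\,v$ is $\E$. The tensor $\Gamma^*(\chi_\psi h_0)$ and its first derivative are $O(e^{-f/4})$. So evaluating this tensor on $v$ instead of $d\Upsilon\,v$ also costs $\E$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{injective}]
Let $\Psi_0^*g_\psi(0)=g_\phi(0)$. Complete Ricci flows with bounded curvature are unique both forward \cite{CZ06} and backward \cite{Ko10} in time. Hence $\Psi_0^*\widetilde g_\psi(t)=\widetilde g_\phi(t)$ for all $t$. Equivalently,
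\[
\Psi_t=\Phi^\psi_t\circ\Psi_0\circ(\Phi^\phi_t)^{-1}
\]
satisfies $\Psi_t^*g_\psi(t)=g_\phi(t)$. Let $\Gamma_t$ be given by Lemma \ref{asymptotic}. By Proposition \ref{existence}(1), $X=f'\partial_s+O(e^{-f/2})$. So for fixed $t$, the maps $\Phi_t^\phi$ and $\Phi_t^\psi$ change $s$ by a bounded amount, and change $(\theta,y)$ by an amount tending to zero as $s\to\infty$. Therefore $\Gamma_t=\Gamma=\gamma\times\beta$ does not depend on $t$.

Fix a unit vector $v\in T_yN$, and define on $\Sigma\times\RR$
\[
u=\phi\;h_0(v,v)-(\psi\circ\gamma)\;(\beta^*h_0)(v,v).
\]
Then $u\in\mathcal H$, and $(\partial_t-f'\partial_s)u=\E$ by Lemma \ref{asymptotic}. As $t\to-\infty$, the integral curves of $\partial_t-f'\partial_s$ run out to $s=\infty$, where $u$ tends to zero. Integrating along them gives $u=\E$. Thus $|u|\le Ce^{-af}$ on $\Sigma\times\RR$, with $a=\frac9{20}$.

On the other hand,
\[
\Delta_fe^{-af}=\big(a^2|\nabla f|^2-a\big)e^{-af}\le-a(1-a)e^{-af},\qquad a(1-a)=\lambda+\tfrac3{400}.
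\]
The maximum principle, applied to the bounded function $e^{af}u$, gives $|u|\le Ce^{-af}e^{-3(t-t_0)/400}$ for $t\ge t_0$. Letting $t_0\to-\infty$, we get $u=0$. Hence $\phi h_0=(\psi\circ\gamma)\beta^*h_0$. So either $\phi=\psi=0$, or $\beta^*h_0$ is a constant multiple of $h_0$. The multiple is $\pm1$, since $\beta$ preserves the $L^2$ norm.
\end{proof}

\section{Encoding a dynamical system}

We now show that $\mathcal H$ is large. Each spherical harmonic carries an arbitrary band-limited signal. Let $P_l$ be the Legendre polynomial of degree $l$ in the third coordinate of $\theta\in S^2$. Let $\mathcal B$ be the set of smooth functions $a$ on $\RR$ with $|a^{(j)}|\le100^{-j}$ for all $j\ge0$. On $\mathcal B$, locally uniform convergence implies locally uniform convergence of all derivatives.

\begin{Lemma}\label{channel}
For each $l\ge0$ there are a constant $C_l$ and a function $w_l(s)$, positive for $s>0$, with the following property. For every $a\in\mathcal B$ there is a function
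\[
\phi_{l,a}=e^{-f/2}\,w_l(s)\,U_{l,a}(s,t)\,P_l\in\mathcal H
\]
with $\|\phi_{l,a}\|\le C_l$ and $U_{l,a}(0,t)=a(t)$. The map $a\mapsto\phi_{l,a}$ commutes with time translations and is continuous for locally uniform convergence. If $a$ is constant, then $U_{l,a}\equiv a$.
\end{Lemma}

\begin{proof}
As in (\ref{conj}), the function $\phi=e^{-f/2}w$ solves the equation in (\ref{linear}) if and only if
\[
\partial_tw=\Delta w-\big(\tfrac1{100}+\tfrac14R_0\big)w.
\]
Let $w_l\sim s^l$ be the solution, regular at $s=0$, of
\[
\varphi^{-2}(\varphi^2w_l')'=\Big(\frac{l(l+1)}{\varphi^2}+\frac1{100}+\frac{R_0}4\Big)w_l.
\]
It is positive and increasing for $s>0$. The function $\rho=w_l'/w_l$ satisfies $\rho'+\rho^2\le\frac1{100}+o(1)$ as $s\to\infty$. So $\limsup\rho\le\frac1{10}$, and $w_l\le C_le^{s/9}$.

Let $m=\varphi^2w_l^2$. For $s>0$, the function $w=w_lUP_l$ solves the equation above provided that $\partial_tU=m^{-1}\partial_s(m\,\partial_sU)$. Define
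\[
v_0=1,\qquad v_{j+1}(s)=\int_0^s\frac1{m(x)}\int_0^xm(\xi)v_j(\xi)\,d\xi\,dx,\qquad U_{l,a}=\sum_{j\ge0}v_j(s)\,a^{(j)}(t).
\]
Since $m$ is increasing, induction gives $0\le v_j\le s^{2j}/(2j)!$ and $0\le v_{j+1}'\le s^{2j+1}/(2j+1)!$. Also $m^{-1}(mv_{j+1}')'=v_j$. Hence the series can be differentiated term by term, it solves the equation for $U$, and $|U_{l,a}|\le\cosh(s/10)$. Since $\frac19+\frac1{10}<\frac14$ and $f/s\to1$, we obtain $|\phi_{l,a}|\le C_le^{-f/4}$ after enlarging $C_l$.

Finally, $\phi_{l,a}$ is a locally bounded solution on $(\Sigma\setminus\{o\})\times\RR$. As $\dim\Sigma=3$, there are cutoff functions that vanish near $o$ and tend to $1$, and whose first and second derivatives tend to zero in $L^1$. So $\phi_{l,a}$ is a distributional solution on $\Sigma\times\RR$, and it is smooth. The remaining assertions can be read off from the series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)--(3)]
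Choose continuous functions $c_l:Z\to[0,1]$, $l\ge2$, that separate the points of $Z$, and let $c_0=c_1\equiv1$. Let $T_0=200\pi$ and $\Pi(x)=\big(\frac{\sin\pi x}{\pi x}\big)^2$. Recall that $\sum_{j\in\mathbb Z}\Pi(x-j)=1$, that $\Pi(0)=1$, and that $\Pi$ vanishes at the other integers. Put
\[
a_{l,p}(t)=\sum_{j\in\mathbb Z}c_l(F^jp)\,\Pi(t/T_0-j).
\]
The partial sums take values in $[0,1]$ and have exponential type at most $2\pi/T_0=\frac1{100}$. By Bernstein's inequality, $a_{l,p}\in\mathcal B$. This function depends continuously on $p$, and
\[
a_{l,p}(0)=c_l(p),\qquad a_{l,F(p)}(t)=a_{l,p}(t+T_0),\qquad a_{0,p}=a_{1,p}\equiv1.
\]
Now define
\begin{equation}\label{code}
\phi_p=\varepsilon\sum_{l\ge0}2^{-l-1}C_l^{-1}\phi_{l,a_{l,p}}\in\mathcal H.
\end{equation}
Then $\|\phi_p\|\le\varepsilon$ and $\phi_{F(p)}(\cdot,t)=\phi_p(\cdot,t+T_0)$, and $\phi_p$ is continuous in $p$. Let
\[
g_p(t)=T_0^{-1}\,\widetilde g_{\phi_p}(T_0t)\times g_{\RR^{n-8}}
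\]
on $M\times\RR^{n-8}\cong S^2\times\RR^{n-2}$. Continuity in $p$ and item (2) follow from Proposition \ref{existence}(3). Item (1) follows from Propositions \ref{existence} and \ref{entropy}, since $\nu$ is scale invariant.

Suppose that $g_p(0)$ and $g_q(0)$ are isometric. As $M$ is simply connected, uniqueness of the de Rham decomposition allows us to cancel the Euclidean factor. Proposition \ref{injective} then gives $\phi_p=\pm\phi_q\circ\gamma$. We compare the components in the spherical harmonics of each degree. In degree $0$, both $\phi_p$ and $\phi_q$ have the same positive component, so the sign is $+$. In degree $1$ we then get $P_1\circ\gamma=P_1$. So $\gamma$ preserves the third coordinate, and $P_l\circ\gamma=P_l$ for every $l$. Therefore $U_{l,a_{l,p}}=U_{l,a_{l,q}}$ for every $l$. Evaluating at $s=0$ and $t=0$ gives $c_l(p)=c_l(q)$ for all $l$, and so $p=q$. This proves (3).
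\end{proof}

\section{Applications to steady solitons}

If $\phi$ is independent of time, then so is $g_\phi$, by Proposition \ref{existence}(3). Equation (\ref{deturck}) then says that $g_\phi$ is a steady soliton with vector field $X(g_\phi)$. We show that this vector field is a gradient.

\begin{Lemma}\label{gradient}
If $\phi\in\mathcal H$ is independent of time and $\|\phi\|\le\varepsilon$, then $X(g_\phi)$ is a gradient with respect to $g_\phi$.
\end{Lemma}

\begin{proof}
Write $g=g_\phi$, $X=X(g)$, and $\omega=g(X,\cdot)$. We first compute with respect to $g$. The trace of $2\Ric=\Lie_Xg$ is $R=\Div X$. Taking the divergence and using the Bianchi identity, we get $\Delta\omega+\Ric(X,\cdot)=0$. So the Hodge Laplacian of $\omega$ is $-2\Ric(X,\cdot)$. On the other hand, $\Lie_X\omega=(\Lie_Xg)(X,\cdot)=2\Ric(X,\cdot)$. Both operators commute with $d$, and hence the $2$-form $A=d\omega$ satisfies
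\[
\mathcal PA=0,\qquad\mathcal P:=\Delta_L^g+\Lie_X.
\]

Since $h_0(\nabla f,\cdot)=0$, we have $\omega=df+k_\phi(\nabla f,\cdot)+g(W(g),\cdot)$. So $\|A\|_{2,1/2}<\infty$ by Proposition \ref{existence}(1). The operator $\mathcal P-\LL$ has order two, and its coefficients have $C^\alpha$ norm at most $C\varepsilon$. Regarding $A$ as a time-independent tensor, we have $(\partial_t-\LL)A=(\mathcal P-\LL)A$. Proposition \ref{inverse} gives
\[
\|A\|_{2,1/2}\le C\varepsilon\|A\|_{2,1/2}.
\]
Thus $A=0$ for small $\varepsilon$. As $M$ is simply connected, $\omega$ is exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{steady}]
If $g_p(0)$ is a steady soliton, then by uniqueness \cite{CZ06} its Ricci flow moves by diffeomorphisms. So $g_p(1)$ is isometric to $g_p(0)$, and Theorem \ref{main}(2)(3) gives $F(p)=p$.

Conversely, let $F(p)=p$. Then each $a_{l,p}$ is the constant $c_l(p)$, so $\phi_p$ in (\ref{code}) is independent of time. By Lemma \ref{gradient}, $g_p(0)$ is a steady gradient soliton. For the last assertion, let $F$ be the identity map of the Hilbert cube.
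\end{proof}

\appendix
\appendixpage

\section{Approximation by flows on closed manifolds}

Here we prove Theorem \ref{main}(4). Fix $\phi$ with $\|\phi\|\le\varepsilon$, and let $h=g_\phi-g_0$.

\begin{Lemma}\label{decay}
The tensor $h$ and its derivatives tend to zero as $s+r\to\infty$.
\end{Lemma}

\begin{proof}
As $s\to\infty$, this follows from Proposition \ref{existence}. Consider a sequence of base points with $s$ bounded and $r\to\infty$. Along a subsequence, $(M,g_0)$ converges to $\Sigma\times\RR^5$, and $\phi h_0\to0$ by Lemma \ref{eigen}. The tensor $k_\phi$ converges to a solution $k$ of $(\partial_t-\LL)k=Q(k)$ with $\|k\|_{2,1/2}\le C\varepsilon^2$. By Proposition \ref{inverse} and (\ref{quad}), $\|k\|_{2,1/2}\le C\|k\|_{2,1/2}^2$. So $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
By scaling and a diagonal argument, it suffices to fix $T\ge1$ and to approximate the product of $\widetilde g_\phi(t)$ with $\RR^{n-8}$ on $[-T,T]$. The bound on $\mu$ is required for $\tau\le T$ and must not depend on $T$.

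Let $L$ be large. On $\Sigma$, use a fixed cutoff function of $s/L$ to interpolate between $\varphi(s)$, for $s\le L/2$, and the constant $\varphi(L)$, for $s$ near $L$. Then double $\{s\le L\}$ across its boundary. Do the same with $b_1$ and $b_2$ on $N$. In the interpolation regions the radii of the spheres tend to infinity with $L$, while their derivatives stay bounded. So these regions become flat as $L\to\infty$. Take the product of the two doubles with a flat $(n-8)$-torus of side $L$. On one copy of $\{s,r\le L/2\}$, add the tensor $h(-T)$ multiplied by a cutoff function of $s/L$ and $r/L$. This gives a closed manifold $(M_L,g_L)$, with bounded geometry uniformly in $L$.

By Lemma \ref{decay}, every pointed limit of $(M_L,g_L)$ as $L\to\infty$ is the product of $\RR^{n-8}$ with one of the \emph{models}
\[
(M,g_\phi(-T)),\qquad\Sigma\times N,\qquad\Sigma\times\RR^5,\qquad\RR^3\times N,\qquad\RR^8.
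\]
Each of these products has $R\ge0$ and $\nu\ge-Y_0(n)$, by Proposition \ref{entropy} and its proof. Each is the initial metric of a Ricci flow that exists for all later times and has $|{\Rm}|\le\Lambda_0$, for a fixed constant $\Lambda_0$.

Run the Ricci flow $g_L(t)$ from $g_L$ at time $-T$. We claim that, for large $L$, it exists on $[-T,T]$ and satisfies $|{\Rm}|<2\Lambda_0$. Otherwise, along a sequence $L\to\infty$, take a point and a first time at which $|{\Rm}|=2\Lambda_0$. By Shi's estimates and Hamilton's compactness theorem, a subsequence of the flows based at these points converges smoothly. The limit is a complete flow with bounded curvature that starts from a model, and it has $|{\Rm}|=2\Lambda_0$ somewhere. This contradicts uniqueness \cite{CZ06}. With a fixed base point, the same compactness and uniqueness show that $g_L(t)$ converges to the required flow.

It remains to bound the entropy. By Perelman's monotonicity, it suffices to bound $\mu(g_L,\tau)$ for $\tau\le3T$. Each model is $2$-bi-Lipschitz to a metric with nonnegative Ricci curvature. So for large $L$, volume doubling holds at scale $\sqrt T$ with a constant depending only on $n$. Hence there are functions $\zeta_j$, supported in balls of radius $2\sqrt T$ that overlap at most $C(n)$ times, with
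\[
\sum_j\zeta_j^2=1,\qquad\sum_j|\nabla\zeta_j|^2\le C(n)/T.
\]
On each of these balls, $g_L$ is arbitrarily $C^2$-close to a model when $L$ is large. Lemma \ref{compare} with $A=1/T$ shows that $\W(g_L,u,\tau)\ge-Y_1(n)$ whenever $\tau\le3T$ and $u$ is supported in such a ball.

For a general $u$ with $\int u^2=1$, let $m_j=\int\zeta_j^2u^2$ and $u_j=m_j^{-1/2}\zeta_ju$, omitting the indices with $m_j=0$. Then
\begin{align*}
\W(g_L,u,\tau)={}&\sum_jm_j\W(g_L,u_j,\tau)-\sum_jm_j\log m_j\\
&+\int u^2\sum_j\zeta_j^2\log\zeta_j^2-4\tau\int u^2\sum_j|\nabla\zeta_j|^2.
\end{align*}
The second term is nonnegative, and the last two are at least $-C(n)$. Thus $\mu(g_L,\tau)\ge-Y_1(n)-C(n)$ for all $\tau\le3T$. After enlarging $\Lambda$ and $Y$, this proves (4).
\end{proof}

\end{document}
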